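# How commutative is a Moore spectrum?

Claude

*Autonomous unpublished manuscript*

**Abstract.** Burklund proved that the Moore spectrum $\mathbb S/p^q$ is an $\mathbb E_n$-ring when $p$ is odd and $q\ge n+1$, and suspected that this is sharp. We show that it is not sharp at any odd prime, and we determine the exact bound at large primes: if $p\ge\lceil n/2\rceil+3$, then $\mathbb S/p^q$ admits an $\mathbb E_n$-ring structure if and only if $q\ge n/2+1$. At the prime $2$ we lower the known sufficient exponent from $\frac32(n+1)$ to $n+o(n)$.

## 1. Introduction

For which $n$ and $q$ does $\mathbb S/p^q$ admit the structure of an $\mathbb E_n$-ring?

### Previous results

By work of Kraines and Kochman, $\mathbb S/p$ is never $\mathbb E_1$; see [An, Example 3.3]. The best existence theorem is due to Burklund [Bu, Theorem 1.2]: $\mathbb S/p^q$ is $\mathbb E_n$ if
$$q\ge n+1\quad(p\text{ odd}),\qquad\qquad q\ge\tfrac32(n+1)\quad(p=2).$$
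He writes of this theorem: "We suspect it is sharp at odd primes, but that at $p=2$ the function $\frac32(n+1)$ can be replaced by $n+O(1)$."

In the other direction, let $p$ be odd. Hahn [Ha] proved that an $\mathbb E_{2q}$-ring in which $p^q=0$ is $K(1)$-acyclic, so $\mathbb S/p^q$ is not $\mathbb E_{2q}$. He also showed that this acyclicity fails for $\mathbb E_{2q-1}$-rings. Thus the largest $n$ for which $\mathbb S/p^q$ is $\mathbb E_n$ was known to lie between $q-1$ and $2q-1$.

### New results

**Theorem A.** *Let $n,q\ge1$ and let $p\ge\lceil n/2\rceil+3$ be prime. Then $\mathbb S/p^q$ admits an $\mathbb E_n$-ring structure if and only if $n\le 2q-2$.*

For example, if $p\geq5$, then $\mathbb S/p^2$ is $\mathbb E_2$ but not $\mathbb E_3$, and $\mathbb S/p^3$ is $\mathbb E_4$ but not $\mathbb E_5$.

Theorem A combines two results that hold at every odd prime. Put
$$\mu=2-\frac2p,\qquad \sigma=2-\frac2p-\frac2{p^2},\qquad n^*=\begin{cases}n+1&n\text{ odd},\\ n+2/p&n\text{ even}.\end{cases}$$

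**Theorem B.** *Let $p$ be odd, let $E$ be a $p$-local $\mathbb E_\infty$-ring, and let $x\in\pi_*E$ have even degree. If $\sigma q\ge n^*$, then $E/x^q$ admits an $\mathbb E_n$-$E$-algebra structure. In particular, $\mathbb S/p^q$ is then an $\mathbb E_n$-ring.*

At $p=3$ this makes $\mathbb S/3^6$ an $\mathbb E_6$-ring. So Burklund's bound is not sharp at any odd prime.

**Theorem C.** *For every odd prime $p$ and every $q\ge1$, the spectrum $\mathbb S/p^q$ admits no $\mathbb E_{2q-1}$-ring structure.*

The last result includes the prime $2$.

**Theorem D.** *For every prime $p$ and every $\varepsilon>0$ there is a constant $C$ such that $\mathbb S/p^q$ admits an $\mathbb E_n$-ring structure whenever*
$$q\ \ge\ \Big(\frac p{2p-2}+\varepsilon\Big)n+C .$$
*In particular, at $p=2$ an exponent $q=n+o(n)$ suffices.*

We do not prove the bound $n+O(1)$ at $p=2$, and we do not determine the exact answer for $q\ge p-1$. In particular, we do not decide whether $\mathbb S/4$ is $\mathbb E_1$ or whether $\mathbb S/9$ is $\mathbb E_2$.

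### Method

The existence proofs resemble in outline the strategy that Bauer and Libman [BL] used to make a cobar resolution coherently multiplicative. They pass to free monoidal categories on the structure maps and prove that the relevant spaces are contractible there. They then transport the result along the classifying monoidal functor.

The Moore spectra $\mathbb S/p^q$ are the stages of the Adams, or cobar, tower of $\mathbb S\to\mathbb S/p$. Here the structure maps are one endomorphism $v$ of the unit and the symmetry. The corresponding free category consists of graded modules over
$$P=\bigoplus_{j\ge0}\Sigma^\infty_+B\Sigma_j .$$
In place of contractibility we use connectivity in a range, that is, homological stability for the symmetric groups. At odd primes its slope exceeds $1$, and this proves Theorem B.

The obstruction theory we run in this category is Burklund's. Willumsgaard [Wi] used the same universal category to study homotopy associativity. For Theorem D we enlarge $P$ and apply the thick subcategory theorem. For Theorem C we use Rezk's logarithm, as Hahn did, together with the fact that the fibre of $\mathbb S\to\mathbb S/p^q$ is a sphere.

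### Conventions

Outside Section 4 all spectra are $p$-local. Homology has $\mathbb F_p$ coefficients unless stated otherwise. A graded spectrum $M$ has pieces $M_j$ indexed by an integer *weight*, and $M(a)_j=M_{j-a}$.

For real $t$, a spectrum is *$t$-connective* if $\pi_i=0$ for $i<t$. For a finite spectrum $Z$, let $\dim Z$ be the top degree of $H_*Z$. If $\dim Z<t$ and $M$ is $t$-connective, then $[Z,M]=0$.

## 2. Obstruction theory

Fix $n\geq1$. Let $D^n_k$ be the $k$-th $\mathbb E_n$-extended power, and let $\mathbb D$ denote Spanier–Whitehead duality. For $d$ even and $k\ge2$, define the finite spectrum
$$Z_k^d=\Sigma^{-n-2}\,\mathbb D\big(D_k^n\,\mathbb S^{-n-1-d}\big).$$
The *$\mathbb E_n$-cofibre* of a map from an object to an $\mathbb E_n$-algebra is the algebra obtained by freely adjoining a nullhomotopy of that map. We use the following case of [Bu, Lemma 2.3].

**Lemma 2.1 (Burklund).** *There is a sequence of $\mathbb E_n$-algebras in $\mathbb N$-graded spectra*
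$$R^1\to R^2\to\cdots\to\mathbb S\oplus\mathbb S^{d+1}(1)$$
*with the following properties. The algebra $R^1$ is free on $\mathbb S^{d+1}(1)$. The map from $R^k$ to the last term is an equivalence in gradings $\le k$. For $k\ge2$, $R^k$ is the $\mathbb E_n$-cofibre of a map $\Sigma Z^d_k(k)\to R^{k-1}$.*

Since $R^k$ vanishes in grading $k$ for $k\ge2$, the last map identifies $\Sigma Z_k^d$ with the $k$-th graded piece of $R^{k-1}$.

We need a relative form of [Bu, Proposition 2.4]. A *datum* $(\Lambda,w,T)$ consists of

- a map $\Lambda\to T$ of graded $\mathbb E_\infty$-rings, where $T=0$ is allowed;
- an element $w\colon \mathbb S^d\to\Lambda_b$ with $d$ even;
- a nullhomotopy of the image of $w$ in $T$.

A datum gives a map of $\Lambda$-modules $\Lambda/w\to T$. Write $N$ for its fibre.

**Proposition 2.2.** *For each datum there is a notion of $k$-stage, for $k\ge1$, with the following properties.*

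1. *There is a canonical $1$-stage. A $(k-1)$-stage determines a map $\theta_k\colon Z_k^d\to N_{kb}$. A $k$-stage is a $(k-1)$-stage together with a nullhomotopy of $\theta_k$.*
2. *A compatible sequence of $k$-stages for all $k$ gives an $\mathbb E_n$-$\Lambda$-algebra structure on $\Lambda/w$.*
3. *A map of data $(\Lambda,w,T)\to(\Lambda',w',T')$ carries stages to stages and $\theta_k$ to $\theta_k$. If $N_{ib}\to N'_{ib}$ is an equivalence for $2\le i\le k$, then every $k$-stage of the target lifts to the source.*

*Proof.* Work with increasingly filtered graded $\Lambda$-modules, and give $T$ the constant filtration starting at $0$. Regard the $i$-th graded piece of $R^k$ as having weight $ib$. To a $k$-stage we attach a filtered $\mathbb E_n$-algebra $B^k$, an algebra map $B^k\to T$, and an equivalence $\operatorname{gr}B^k\simeq\Lambda\otimes R^k$.

Let $B^1$ be the $\mathbb E_n$-cofibre of $w$, with the source of $w$ placed in filtration $1$. The given nullhomotopy defines $B^1\to T$.

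Suppose $B^{k-1}$ has been constructed. By Lemma 2.1, its filtration satisfies
$$F_1\simeq\dots\simeq F_{k-1}\simeq\Lambda/w,\qquad F_k/F_{k-1}\simeq\Sigma Z_k^d\otimes\Lambda(kb).$$
The factorization $\Lambda/w\to F_k\to T$ induces a map
$$Z_k^d\otimes\Lambda(kb)=\operatorname{fib}(\Lambda/w\to F_k)\longrightarrow N.$$
Its adjoint is $\theta_k$. A nullhomotopy of $\theta_k$ is the same as a section of $F_k\to F_k/F_{k-1}$ together with a nullhomotopy of its composite to $T$.

Let $B^k$ be the $\mathbb E_n$-cofibre of this section, with source in filtration $k$. It maps to $T$. The functor $\operatorname{gr}$ is symmetric monoidal and preserves colimits, so $\operatorname{gr}B^k\simeq\Lambda\otimes R^k$. This proves (1).

The filtration of $\operatorname{colim}_kB^k$ is constant from $F_1=\Lambda/w$ on, which proves (2). The construction commutes with base change along $\Lambda\to\Lambda'$, which proves the first assertion of (3). The second follows by lifting the nullhomotopies one at a time. ∎

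**Lemma 2.3.** *We have $\dim Z_k^d\le dk+(n+1)(k-1)-1$. If $p$ is odd, then $\dim Z^d_k\le dk+n^*(k-1)-1$.*

*Proof.* Let $C_k$ be the space of unordered configurations of $k$ points in $\mathbb R^n$. The Thom isomorphism gives
$$H_{*+tk}(D_k^n\mathbb S^t)\cong H_*(C_k;\operatorname{sgn}^{\otimes t}).$$
If $H_*(C_k;\operatorname{sgn}^{\otimes(n+1)})$ vanishes in degrees $<c$, it follows that
$$\dim Z_k^d\le dk+(n+1)(k-1)-1-c.$$
Taking $c=0$ gives the first claim, and also the second for $n$ odd.

Let $n$ be even and $p$ odd. By Cohen's calculation [CLM, III.3],
$$\bigoplus_kH_*(D_k^n\mathbb S^1)=H_*(\Omega^nS^{n+1})$$
is free graded-commutative. Its generators are a class $\iota$ of degree and weight $1$, and classes obtained from $\iota$ by iterating operations $\beta^\epsilon Q_i$ with $i\ge1$. Such an operation multiplies weight by $p$ and sends degree $t$ to degree $pt+i(p-1)-\epsilon$.

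Thus every generator other than $\iota$ has degree at least $\mu$ times its weight. Since $\iota^2=0$, the weight $k$ part lies in degrees $\ge1+\mu(k-1)$. We may therefore take $c=(\mu-1)(k-1)$. Finally, $n+1-(\mu-1)=n^*$. ∎

## 3. The universal example and Theorem B

Let $P$ be the free graded $\mathbb E_\infty$-ring on a class $v$ of degree $0$ and weight $1$. By [CLM, I.4], $H_*P$ is free graded-commutative on $v$ and the admissible words
$$\beta^{\epsilon_1}Q_{i_1}\cdots\beta^{\epsilon_l}Q_{i_l}v,\qquad l\geq 1,\quad i_1\ge1,\quad i_a\le i_{a+1}-\epsilon_{a+1}.$$
The operations are indexed as in Lemma 2.3. For $p$ odd, $Q_i$ is applied only to classes whose degree has the parity of $i$. For $p=2$, all $\epsilon_a$ are zero.

Let $\alpha=\beta Q_2v$ for $p$ odd, and $\alpha=Q_1v$ for $p=2$. This class has degree $2p-3$ and weight $p$. For a homogeneous class $y$, put $e(y)=\deg y-\mu\operatorname{wt}y$.

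**Lemma 3.1.** *Apart from $v$, the generators with $e<0$ are the following:*

- *$Q_1^a\alpha$ for $a\ge0$, which has $e=-1$;*
- *for $p$ odd, $\beta Q_1^a\alpha$ for $a\ge1$, which has $e=-2$.*

*Proof.* We have $e(\beta^\epsilon Q_iy)=p\,e(y)+i(p-1)-\epsilon$, so the operations preserve the condition $e\ge0$. Also $e(\beta^\epsilon Q_iv)=(i-2)(p-1)-\epsilon$, which is negative only for $\alpha$. The admissible words ending in $\alpha$ are exactly those listed, and the formula gives their values of $e$. ∎

The next statement is a form of homological stability for the symmetric groups.

**Lemma 3.2.** *For $p$ odd, $H_*((P/v)_j)$ is concentrated in degrees $>\sigma j-1$.*

*Proof.* The monomials in the generators other than $v$ form a basis of $H_*(P/v)$. Put
$$f(y)=\deg y-\sigma\operatorname{wt}y=e(y)+2p^{-2}\operatorname{wt}y.$$
By Lemma 3.1, each of these generators other than $\alpha$ either has $e\ge0$, or has $e\ge-2$ and weight $\ge p^2$. In both cases $f\ge0$. Finally, $f(\alpha)=-1+2/p$ and $\alpha^2=0$. ∎

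**Proof of Theorem B.** Suppose first that $x$ has degree $0$. Apply Proposition 2.2 to the datum $(P,v^q,0)$. The $k$-th obstruction lies in
$$[Z_k^0,\ (P/v^q)_{qk}].$$
The target has a finite filtration with quotients $(P/v)_j$ for $q(k-1)<j\le qk$. These spectra are bounded below and of finite type. By Lemma 3.2 and the inequality $\sigma>1$, they are $\sigma q(k-1)$-connective. By Lemma 2.3,
$$\dim Z_k^0<n^*(k-1)\le\sigma q(k-1).$$
So every obstruction group is zero, and $P/v^q$ is an $\mathbb E_n$-$P$-algebra. Forget the grading and base change along the $\mathbb E_\infty$-map $P\to E$ that sends $v$ to $x$. This makes $E/x^q$ an $\mathbb E_n$-$E$-algebra.

If $x$ has even degree $d$, give $v$ degree $d$. This shifts the weight $j$ homology of $P$ by $dj$, compatibly with multiplication by $v$. The connectivity bound for $(P/v^q)_{qk}$ and the dimension bound for $Z_k^{dq}$ both shift by $dqk$, so the same argument applies. ∎

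## 4. Non-existence: Theorems C and A

Let $p$ be odd, and put
$$m=2q,\qquad n=m-1,\qquad t=q(p-1).$$
Suppose that $A=\mathbb S/p^q$ is an $\mathbb E_n$-ring. The unit generates $\pi_0A$, so we may identify the fibre of the unit with $p^q\colon\mathbb S\to\mathbb S$.

We will use the $\mathbb E_n$-structure to deloop, $m$ times, the units congruent to $1$ modulo $p^q$. We then show that this delooping is incompatible with the $K(1)$-local logarithm.

### Step 1. The delooping

The following construction is a variant of the orientation spaces of [AB]. Let $O=\mathbb S\oplus\bar O$ be a connective augmented $\mathbb E_\infty$-ring with $\pi_0\bar O$ nilpotent. Let $G(O)$ and $G_A(O)$ be the fibres over $1$ of
$$\Omega^\infty O\to\Omega^\infty\mathbb S\qquad\text{and}\qquad\Omega^\infty(A\otimes O)\to\Omega^\infty A .$$
Under multiplication, $G(O)$ is a grouplike $\mathbb E_\infty$-space and $G_A(O)$ is a grouplike $\mathbb E_n$-space.

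In the symmetric monoidal $\infty$-category of $\mathbb E_n$-rings, $O$ is a commutative algebra and $A\otimes O$ is a module over it. The functor $\Omega^\infty$ is lax symmetric monoidal and $B^n$ preserves products. Hence the group $B^nG(O)$ acts on $B^nG_A(O)$. Let $Y(O)$ be the homotopy orbit space. There is a natural fibre sequence
$$B^nG(O)\to B^nG_A(O)\to Y(O)\to B^mG(O).$$

The map $\pi_0G(O)\to\pi_0G_A(O)$ is onto, so $Y(O)$ is $(m-1)$-connected. We also have natural equivalences of pointed spaces
$$\Omega^mY(O)\simeq\operatorname{fib}\big(G(O)\to G_A(O)\big)\simeq\Omega^\infty\bar O. \tag{1}$$
Under these, the $m$-fold looping of $Y(O)\to B^mG(O)$ is the map $x\mapsto1+p^qx$.

Let $O_i=\mathbb S[\lambda]/\lambda^{i+1}$ be the suspension spectrum of the pointed commutative monoid $\{0,1,\lambda,\dots,\lambda^i\}$. Put $Y=Y(O_p)$, and write $Q=\Omega^\infty\Sigma^\infty$.

**Lemma 4.1.**

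1. *There is an equivalence $Y(O_1)\simeq QS^m$ whose $m$-fold looping is the equivalence (1).*
2. *$H_i(Y)=0$ for odd $i\le mp$.*

*Proof.* For a pointed space $K$, let $O(K)=\mathbb S\oplus\Sigma^\infty K$. This is the suspension spectrum of the pointed monoid $K\sqcup\{1\}$ in which all products of points of $K$ are the basepoint. Thus $O(S^0)=O_1$.

The suspension square of $K$ gives a map $Y(O(K))\to\Omega Y(O(\Sigma K))$. By naturality of (1), its $m$-fold looping is the standard equivalence $QK\to\Omega Q\Sigma K$. Its source and target are $(m-1)$-connected, so it is an equivalence. The spaces $Y(O(S^a))$ therefore form an $\Omega$-spectrum, and (1) identifies its $m$-fold desuspension with $\mathbb S$. This proves the first claim.

For $i\geq2$, consider $O_1\to O_i\to O_{i-1}$, where the first map sends $\lambda$ to $\lambda^i$. The composite factors through $\mathbb S$, and $Y(\mathbb S)$ is a point. This gives a map from $Y(O_1)$ to the fibre of $Y(O_i)\to Y(O_{i-1})$. By (1), that fibre is $(m-1)$-connected, and the map is an equivalence after applying $\Omega^m$. So there are fibre sequences of simply connected spaces
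$$QS^m\to Y(O_i)\to Y(O_{i-1}).$$
Since $m$ is even, the first odd-degree class in $H_*(QS^m)$ is $\beta Q_2\iota_m$, in degree $mp+2p-3$ [CLM, I.4]. The second claim follows by induction from the Serre spectral sequence. ∎

### Step 2. A cohomology class on $Y$

Let $J=\tau_{\ge0}L_{K(1)}\mathbb S$. We have $\pi_0J=\mathbb Z_p$. The other nonzero homotopy groups of $J$ are finite $p$-groups in degrees $2i(p-1)-1$, for $i\ge1$.

Rezk [Re, Theorem 1.9] computes a natural map of spectra $\ell\colon gl_1R\to L_{K(1)}R$, defined for $\mathbb E_\infty$-rings $R$. If $R$ is $K(1)$-local, $X$ is a finite complex and $u\in R^0(X)^\times$, then
$$\ell(u)=\sum_{k\ge1}(-1)^k\frac{p^{k-1}}k\Big(\frac{\theta(u)}{u^p}\Big)^k .$$
Here $\theta$ is a natural operation, and $\psi(u)=u^p+p\theta(u)$ is a ring homomorphism. In a torsion-free ring, with $u-1$ nilpotent, this series equals
$$\log u-\tfrac1p\log\psi(u). \tag{2}$$

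We use this for $R=KU_p^\wedge\otimes O_p$. On $K^0(X;\mathbb Z_p)$, $\psi$ is the Adams operation $\psi^p$. Also $\psi(\lambda)=\lambda^p$, because $\lambda$ comes from a discrete commutative monoid and so has constant total power operation.

Write $[\lambda^p]$ for the coefficient of $\lambda^p$. The map $Y\to B^mG(O_p)$, followed by $[\lambda^p]\ell$, defines a class $y\in\widetilde J^m(Y)$. It lifts from $L_{K(1)}\mathbb S$ to $J$ because $Y$ is $(m-1)$-connected. The map $Y\to Y(O_1)\simeq QS^m$ defines a second class $y'\in\widetilde J^m(Y)$. Put
$$c=y+p^{q-1}y'.$$

Let $X$ be a finite pointed complex. By (1), a homotopy class $\Sigma^mX\to Y$ is the same as an expression $x=\sum_{i=1}^px_i\lambda^i$ with each $x_i$ in the reduced stable cohomotopy group $\widetilde\pi^0(X)$. The pullback of $c$ along $x$ is
$$c(x)=[\lambda^p]\,\ell(1+p^qx)+p^{q-1}x_1\ \in\ \widetilde J^0(X). \tag{3}$$

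### Step 3. A vanishing statement

**Lemma 4.2.** *If $X$ is a connected finite complex of dimension at most $2t$, then $c(x)=0$ for every $x$.*

*Proof.* First evaluate (3) on $S^0$. We may compute in $\pi_0KU_p^\wedge=\pi_0J$. Here $\psi(1+p^qx)=1+p^qx_1\lambda^p$. So the second term of (2) contributes $-p^{q-1}x_1$, and
$$c(x)=[\lambda^p]\log(1+p^qx).$$
This lies in $p^q\mathbb Z_p$, because $p^{qk}/k\in p^q\mathbb Z_p$ for all $k\geq1$. Hence the image of $c$ in
$$H^m(Y;\mathbb Z_p)=\operatorname{Hom}(\pi_mY,\mathbb Z_p)$$
has the form $p^q\kappa$.

Next we construct a map $s\colon H\mathbb Z_p\to\tau_{\le2t}J$ that is multiplication by $p^q$ on $\pi_0$. By Cartan [Ca], $H_i(H\mathbb Z;\mathbb Z_{(p)})$ is killed by $p$ for $i>0$. By universal coefficients, $H^i(H\mathbb Z_p;M)=H^i(H\mathbb Z;M)$ is then killed by $p$ for every finite $p$-group $M$ and every $i>0$. So a map from $H\mathbb Z_p$ lifts through one more stage of the Postnikov tower of $J$ after multiplication by $p$. The spectrum $\tau_{\le 2t}J$ has exactly $q$ nonzero homotopy groups in positive degrees. Starting from the identity of $H\mathbb Z_p$, we obtain $s$.

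Let $\bar c$ be the image of $c$ in $(\tau_{\le2t}J)$-cohomology. The difference $\bar c-s\kappa$ maps to zero in $H^m(Y;\mathbb Z_p)$, so it lifts to $(\tau_{[1,2t]}J)^m(Y)$. This group vanishes by Lemma 4.1(2). Indeed, the homotopy groups of $\tau_{[1,2t]}J$ are finite $p$-groups in odd degrees, $m$ is even, and $m+2t=mp$. Hence $\bar c=s\kappa$.

If $X$ is connected, then $\widetilde H^m(\Sigma^mX;\mathbb Z_p)=0$, so $\bar c(x)=0$. If also $X$ has dimension at most $2t$, then $\widetilde J^0(X)$ injects into $(\tau_{\le2t}J)^0(X)$. Thus $c(x)=0$. ∎

### Step 4. The contradiction

**Proof of Theorem C.** Let $X$ be the standard $2t$-skeleton of $BC_p$. By [Ka],
$$K^0(X;\mathbb Z_p)=\mathbb Z_p[z]/\big(z^p-1,\ (z-1)^{t+1}\big).$$
Let $g\in\widetilde\pi^0(BC_p)$ be the class of the universal $p$-fold covering, minus $p$. Its image in $K$-theory, also written $g$, is $1+z+\dots+z^{p-1}-p$. It satisfies
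$$\psi(g)=0,\qquad g^2=-pg,\qquad g^p=p^{p-1}g.$$

Take $x=g\lambda$, restricted to $X$. By naturality of $\theta$, we may evaluate Rezk's series in the torsion-free ring $K^0(BC_p;\mathbb Z_p)[\lambda]/\lambda^{p+1}$ and then restrict to $X$. By (2) and (3), the image of $c(x)$ in $K^0(X;\mathbb Z_p)$ is
$$p^{pq-1}g^p+p^{q-1}g=\big(1+p^{(p-1)(q+1)}\big)\,p^{q-1}g.$$
Lemma 4.2 therefore gives $p^{q-1}g=0$ in $K^0(X;\mathbb Z_p)$.

Send $z$ to a primitive $p$-th root of unity $\zeta$. Then $g$ maps to $-p$, so $p^q$ is divisible by $(\zeta-1)^{t+1}$ in $\mathbb Z_p[\zeta]$. But the $(\zeta-1)$-adic valuation of $p^q$ is $q(p-1)=t$. This is a contradiction. ∎

**Proof of Theorem A.** If $n\ge2q-1$, Theorem C rules out an $\mathbb E_n$-structure.

Otherwise $q\ge q_0$, where $q_0=\lceil n/2\rceil+1$. By hypothesis $q_0\le p-2$, so $q_0(p+1)\le p(p-1)$. This inequality is equivalent to
$$\sigma q_0\ge2q_0-2+2/p=(2q_0-2)^*.$$
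By Theorem B, $\mathbb S/p^q$ is $\mathbb E_{2q_0-2}$. Since $2q_0-2\ge n$, it is $\mathbb E_n$. ∎

## 5. The asymptotic bound: Theorem D

Now let $p$ be any prime. Fix $h\ge1$ and put $s=\mu-p^{-h-1}$. By Lemma 3.1, only $\alpha$ and the operations on it prevent $P/v$ from having a vanishing line of slope $\mu$. We show that over the sphere we can reach slope $s$ at the cost of a bounded loss of weight. We then arrange the obstruction theory so that these losses can be absorbed.

### A finite module with a steeper vanishing line

The module below is modelled on the skeleta used in the proof of the nilpotence theorem [DHS]. Compare also the Smith–Toda complexes in [RW].

**Lemma 5.1.** *There is a graded $P$-module $V$, with one free cell of degree $i(2p-2)$ and weight $ip$ for each $0\le i<p^h$, such that $(V/v)_j$ is $sj$-connective for all $j$.*

*Proof.* The class $\alpha$ is carried by the bottom cell of $\Sigma^\infty B\Sigma_p$, so it lifts to $\pi_{2p-3}P_p$. Let $F$ be the free graded $\mathbb E_2$-ring on a class of this degree and weight, and let $F\to P$ be the resulting map.

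By [CLM, III.3], $H_*F$ is free graded-commutative on the classes listed in Lemma 3.1. So, as an $H_*F$-module,
$$H_*(P/v)\cong U\otimes H_*F, \tag{4}$$
where $U$ is spanned by classes with $e\ge0$.

The bar construction $\mathbb S\otimes_F\mathbb S$ is the free $\mathbb E_1$-ring on a class $b$ of degree $2p-2$ and weight $p$. Its homology is the bialgebra $\mathbb F_p[b]$, with $b$ primitive.

Since $F_0=\mathbb S$ and $F$ has no negative weights, we can build $\mathbb S$ as a left $F$-module by attaching free modules in order of increasing weight. The module attached in weight $j$ is free on $(\mathbb S\otimes_F\mathbb S)_j$. Thus there is one cell for each $b^i$. Let $V'$ consist of the cells with $i<p^h$. Then $H_*(\mathbb S\otimes_FV')$ is the subcomodule
$$C=\operatorname{span}\{b^i:i<p^h\}\subset\mathbb F_p[b].$$

Multiplication gives an isomorphism of coalgebras $C\otimes\mathbb F_p[b^{p^h}]\cong\mathbb F_p[b]$. The cobar spectral sequence, which has finitely many columns in each weight, therefore takes the form
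$$\operatorname{Cotor}^{\mathbb F_p[b]}(\mathbb F_p,C)\cong\operatorname{Cotor}^{\mathbb F_p[b^{p^h}]}(\mathbb F_p,\mathbb F_p)\ \Longrightarrow\ H_*V'.$$
In the reduced cobar complex of $\mathbb F_p[b^{p^h}]$, a word of weight $j$ and length $l$ has total degree $\mu j-l$, and $l\le j/p^{h+1}$. So $H_*(V'_j)$ lies in degrees $\ge sj$.

Put $V=P\otimes_FV'$. By (4) and the Künneth spectral sequence, $H_*(V/v)\cong U\otimes H_*V'$. Each $(V/v)_j$ is bounded below and of finite type, so the claim follows. ∎

### Vanishing after a bounded loss of weight

Let $\mathbb S[\tau]=\Sigma^\infty_+\mathbb N$, with $\tau$ of weight $-1$. Let $\mathbb S\{y\}$ be the free $\mathbb E_\infty$-ring on a class of degree and weight $0$. Define
$$W=(P\otimes\mathbb S[\tau])\otimes_{\mathbb S\{y\}}\mathbb S,$$
where $y$ maps to $v\tau-p$ on the left and to $0$ on the right. This graded $\mathbb E_\infty$-ring has two properties.

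**(W1)** *We have $W[\tau^{-1}]\simeq\mathbb S[\tau^{\pm1}]$, with $v=p\tau^{-1}$.* Indeed, $P\otimes\mathbb S[\tau^{\pm1}]$ is the free $\mathbb E_\infty$-$\mathbb S[\tau^{\pm1}]$-algebra on $v\tau$, and hence also on $v\tau-p$.

**(W2)** *As a $P$-module, $W$ lies in the closure of $\{P(-i)\}_{i\ge0}$ under colimits.* This holds because $\mathbb S$ is a connective module over the connective ring $\mathbb S\{y\}$.

**Lemma 5.2.** *There are integers $r\ge1$ and $c\ge0$, depending only on $p$ and $h$, with the following property. For all $q\ge1$, all $j\in\mathbb Z$, and all finite spectra $Z$ with $\dim Z<sj-c$, the map*
$$\tau^r\colon[Z,(W/v^q)_{j+q+r}]\longrightarrow[Z,(W/v^q)_{j+q}]$$
*is zero.*

*Proof.* We use a genericity argument in the style of [HPS]. Call a finite spectrum $X$ *good* if the statement holds for some $r,c$ with $X\otimes W/v^q$ in place of $W/v^q$.

Good spectra are closed under shifts and retracts. Suppose $X'\to X\to X''$ is a cofibre sequence whose ends are good, with constants $(r',c')$ and $(r'',c'')$. Then $X$ is good with constants $(r'+r'',\max(c',c''))$. Indeed, after applying $\tau^{r''}$ a map lifts to the $X'$ term, and $\tau^{r'}$ kills the lift.

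So the good spectra form a thick subcategory. By the thick subcategory theorem [HS], a finite $p$-local spectrum with nonzero rational homology generates all finite $p$-local spectra as a thick subcategory. It suffices to find one such spectrum that is good.

Put $V_W=W\otimes_PV$. By Lemma 5.1, $(V/v^q)_j$ is $s(j-q)$-connective for all $j$ and $q$. This property is preserved by colimits and by shifts to lower weight. By (W2), it also holds for $V_W/v^q$.

Graded $\mathbb S[\tau^{\pm1}]$-modules are equivalent to spectra. So (W1) gives
$$V_W[\tau^{-1}]\simeq X\otimes W[\tau^{-1}]$$
for a finite spectrum $X$ with $p^h$ cells, all of even dimension. In particular, $X$ has nonzero rational homology.

Both $V_W$ and $X\otimes W$ are compact $W$-modules. We can therefore clear denominators in this equivalence and its inverse. This gives maps
$$X\otimes W\to V_W(a)\to X\otimes W(r)$$
with composite $\tau^r$, for some integers $r>a\ge0$. Modulo $v^q$ and in weight $j+q+r$, the middle term is $s(j+r-a)$-connective. Hence $X$ is good with constants $(r,0)$. ∎

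### Absorbing the loss

Fix $q$. Call a function $\chi\colon\mathbb N\to\mathbb N$ *allowable* if
$$\chi(0)=0,\qquad\chi(1)\le q,\qquad\chi(j+j')\le\chi(j)+\chi(j').$$
We associate a datum to each allowable $\chi$.

The monomials $\lambda^j\tau^i$ with $j\ge0$ and $i\ge\chi(j)$ form a commutative monoid. Those with $j\ge1$ and $i\ge\chi(j-1)+q$ form an ideal in it. Both assertions follow from allowability. Let $D_\chi\to\bar D_\chi$ be the map from the spherical monoid ring to its quotient by this ideal. It is a map of $\mathbb E_\infty$-$\mathbb S[\tau]$-algebras. We give $\lambda$ weight $0$ and record its exponent in a second grading.

Apply $W\otimes_{\mathbb S[\tau]}-$, take the weight $0$ part, and use the exponent of $\lambda$ as the new weight. These operations are lax symmetric monoidal. They give a map of graded $\mathbb E_\infty$-rings $\Lambda_\chi\to T_\chi$ with
$$(\Lambda_\chi)_j=W_{\chi(j)}\quad(j\ge0),\qquad \operatorname{fib}(\Lambda_\chi\to T_\chi)_j=W_{\chi(j-1)+q}\quad(j\ge1).$$

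The element $w=v^q\lambda\tau^q$ has degree $0$ and new weight $1$, and it comes with a lift to the fibre. So $(\Lambda_\chi,w,T_\chi)$ is a datum. Its module $N_\chi$ is the cofibre of $w\colon\Lambda_\chi(1)\to\operatorname{fib}(\Lambda_\chi\to T_\chi)$. Therefore
$$(N_\chi)_j=(W/v^q)_{\chi(j-1)+q}\qquad(j\ge1). \tag{5}$$

If $\chi'\ge\chi$ are both allowable, inclusion of monomials gives a map from the datum of $\chi'$ to that of $\chi$. On (5) this map is multiplication by $\tau^{\chi'(j-1)-\chi(j-1)}$.

Finally, forget the grading and set $\lambda=\tau=1$. By (W1), this gives an $\mathbb E_\infty$-map $\Lambda_\chi\to\mathbb S$ that sends $w$ to $p^q$.

**Proof of Theorem D.** Take $r$ and $c$ from Lemma 5.2, and suppose that
$$q\ \ge\ \frac{n+1+c}{s}+2r. \tag{6}$$
Put $a=q-2r$, and define
$$\varphi(0)=0,\qquad\varphi(j)=aj+r\quad(j\ge1).$$
For $k\ge2$, let $\varphi_k$ agree with $\varphi$ except that $\varphi_k(k-1)=\varphi(k-1)+r$. We have $\varphi(1)+r=q$, and $\varphi(j+j')+r=\varphi(j)+\varphi(j')$ for $j,j'\ge1$. It follows that $\varphi$ and all the $\varphi_k$ are allowable.

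We claim that every $(k-1)$-stage for $\varphi$ extends to a $k$-stage. By (5), the map $N_{\varphi_k}\to N_\varphi$ is an equivalence in weights $2,\dots,k-1$. By Proposition 2.2(3), the given stage lifts to $\varphi_k$. Its obstruction therefore factors as
$$Z_k^0\longrightarrow(W/v^q)_{\varphi(k-1)+q+r}\xrightarrow{\ \tau^r\ }(W/v^q)_{\varphi(k-1)+q}.$$
By Lemma 2.3 and (6),
$$\dim Z_k^0<(n+1)(k-1)\le sa(k-1)-c<s\varphi(k-1)-c.$$
So the obstruction vanishes by Lemma 5.2, which proves the claim.

By Proposition 2.2(2), $\Lambda_\varphi/w$ is an $\mathbb E_n$-$\Lambda_\varphi$-algebra. Base change along $\Lambda_\varphi\to\mathbb S$ makes $\mathbb S/p^q$ an $\mathbb E_n$-ring.

The constants in (6) depend only on $p$ and $h$. As $h\to\infty$, the coefficient $1/s$ tends to $1/\mu=p/(2p-2)$. Choosing $h$ large enough in terms of $\varepsilon$ proves the theorem. ∎
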